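\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\MI}{MI}
\DeclareMathOperator{\MV}{MV}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\h}{h}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
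\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[An arithmetic Bern\v{s}tein-Ku\v{s}nirenko theorem]
{An arithmetic Bern\v{s}tein-Ku\v{s}nirenko theorem for generic exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G40; Secondary 11G50, 14M25, 52A41}
\keywords{height of points, Laurent polynomials, mixed integrals, Ronkin functions, algebraic subgroups}

\begin{abstract}
We determine the asymptotic height of the zeros of a system of Laurent polynomials with fixed algebraic coefficients and varying exponents. Up to any prescribed relative error, and for all exponents outside a hypersurface, the height of the zero cycle is a sum of mixed integrals of duals of Ronkin functions. This height is shared equally among the zeros that are not torsion.

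We deduce this from a limit formula for the heights of the points where an arbitrary transverse subvariety of a torus meets the algebraic subgroups of complementary dimension. The proof combines Yuan's bigness theorem with Vojta's method.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Bern\v{s}tein-Ku\v{s}nirenko theorem has two halves \cite{Kus76,Ber75}. The number of isolated zeros of $n$ Laurent polynomials in $n$ variables is at most the mixed volume of their Newton polytopes, and it is equal to this mixed volume when the coefficients are generic. Mart\'inez and Sombra \cite{MS19} proved an arithmetic analogue of the first half, in which the height of the zero cycle is bounded by a sum of mixed integrals.

In this paper we prove an asymptotic analogue of the second half. We keep the coefficients fixed and take the \emph{exponents} to be generic. The resulting formula gives the height of the zero cycle, and also the height of each individual zero.

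Let $K\subset\Qb\subset\CC$ be a number field. We give its places $v$ the weights $n_v=[K_v:\QQ_v]/[K:\QQ]$. For $i=1,\dots,n$, fix an absolutely irreducible Laurent polynomial
\[
P_i\in K[y_{i,1}^{\pm1},\dots,y_{i,r_i}^{\pm1}]
\]
whose Newton polytope has dimension $r_i\ge2$. For exponents $m_{i,j}\in\ZZ^n$, consider the Laurent polynomials
\begin{equation}\label{eq:system}
f_i=P_i(x^{m_{i,1}},\dots,x^{m_{i,r_i}})\in K[x_1^{\pm1},\dots,x_n^{\pm1}],\qquad i=1,\dots,n,
\end{equation}
and the $0$-cycle $Z(f_1,\dots,f_n)$ of their isolated zeros in $\Gm^n$, counted with multiplicities. Up to monomial factors, every system whose equations have at least three terms is of this form, with the $P_i$ of degree one.

Set $r=r_1+\dots+r_n$ and let $A\colon\ZZ^r\to\ZZ^n$ be the matrix whose columns are the $m_{i,j}$. We say that the exponents are \emph{$B$-general} if
\[
\det(Au_1,\dots,Au_n)\ne0
\]
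for all linearly independent $u_1,\dots,u_n\in\ZZ^r$ with entries in $[-B,B]$. This condition excludes a hypersurface in the space of exponents, and puts no bound on their relative sizes.

The $v$-adic \emph{Ronkin function} of a nonzero Laurent polynomial $P=\sum_u\alpha_uy^u$ in $r$ variables is the concave function on $\RR^r$ given by
\[
\rho_{P,v}(\xi)=
\begin{cases}
\displaystyle-\int_{(S^1)^r}\log\Big|\sum_u\alpha_u\,\mathrm{e}^{-\langle u,\xi\rangle}\zeta^u\Big|_v\,\mathrm{d}\zeta&\text{if $v$ is Archimedean,}\\[3mm]
\displaystyle-\log\max_u|\alpha_u|_v\,\mathrm{e}^{-\langle u,\xi\rangle}&\text{otherwise,}
\end{cases}
\]
where $\mathrm{d}\zeta$ is the Haar probability measure. Let $\Delta_i\subset\RR^n$ be the image under $A$ of the Newton polytope of $P_i$, and let $\vartheta_{i,v}\colon\Delta_i\to\RR$ be the Legendre-Fenchel dual of $\rho_{P_i,v}\circ A^\vee$. For a lattice polytope $\Delta_0\subset\RR^n$, we denote by $\h_{\Delta_0}$ its canonical height function, which is the Weil height when $\Delta_0$ is the standard simplex. Writing $\MV$ and $\MI$ for the mixed volume and the mixed integral, normalized as in \cite{MS19}, we set
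\[
I(\Delta_0)=\sum_vn_v\MI(0|_{\Delta_0},\vartheta_{1,v},\dots,\vartheta_{n,v}).
\]
Our main result reads as follows.

\begin{theorem}\label{thm:1}
Given $P_1,\dots,P_n$ and $\eps>0$, there is $B$ with the following properties. For all $B$-general exponents and every lattice polytope $\Delta_0$,
\begin{equation}\label{eq:total}
\big|\h_{\Delta_0}(Z(f_1,\dots,f_n))-I(\Delta_0)\big|\le\eps\,I(\Delta_0).
\end{equation}
Moreover, every common zero $x\in\Gm^n(\Qb)$ of the $f_i$ that is not a torsion point satisfies
\begin{equation}\label{eq:each}
\big|\MV(\Delta_1,\dots,\Delta_n)\,\h_{\Delta_0}(x)-I(\Delta_0)\big|\le\eps\,I(\Delta_0).
\end{equation}
\end{theorem}

When the $P_i$ have degree one, $I(\Delta_0)$ is obtained from the upper bound of \cite{MS19} by a single change: at the Archimedean places, the $\ell^1$-norm of a linear form is replaced by its Mahler measure. For $n=1$, the estimate \eqref{eq:total} is the Boyd-Lawton theorem on limits of Mahler measures \cite{Law83}.

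\begin{example}\label{exm:1}
Take $f_i=1+x^{m_{i,1}}+\dots+x^{m_{i,n}}$ for a sequence of exponents that are $B$-general with $B\to\infty$. Suppose that $m_{i,j}/N_i$ tends to the $j$-th vector of the standard basis, for some integers $N_i\ge 1$. Then the Weil height of every non-torsion zero satisfies
\[
N_1\h(x)\longrightarrow
\begin{cases}
\dfrac{2\,\zeta(3)}{3\,\zeta(2)}=0.487\ldots&\text{if $n=2$ and $N_2/N_1\to1$,}\\[3mm]
\dfrac{7\,\zeta(3)}{2\pi^2}=0.426\ldots&\text{if $n=3$ and $N_2/N_1,\,N_3/N_1\to\infty$.}
\end{cases}
\]
The computation is done in Example \ref{exm:2}.
\end{example}

Theorem \ref{thm:1} follows from a statement about general subvarieties of a torus $\TT$. An irreducible subvariety $Y\subset\TT$ is \emph{transverse} if it lies in no translate of a proper subtorus. Let $H$ be an algebraic subgroup of codimension $\dim Y$ such that $Y\to\TT/H$ is dominant, and let $\ol D$ be a nef toric metrized divisor. The points where $Y$ meets a generic torsion translate of $H$ have a \emph{mean height} $\mu_H(\ol D)$, which is an arithmetic intersection number divided by a degree (Definition \ref{def:mean}). We show that, uniformly in $H$, the points of $Y\cap H$ itself have this height.

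\begin{theorem}\label{thm:2}
Let $Y\subset\TT$ be a transverse subvariety over $\Qb$ and $\eps>0$. There is a finite union $\Sigma$ of proper algebraic subgroups of $\TT$ with the following property. Let $H$ be an algebraic subgroup of codimension at least $\dim Y$, and $y\in(Y\cap H)(\Qb)\setminus\Sigma$. Then $Y\to\TT/H$ is dominant, and
\[
\big|\h_{\ol D}(y)-\mu_H(\ol D)\big|\le\eps\,\big(\mu_H(\ol D)+\mu_H(\ol D^{\mathrm{can}})\big)
\]
for every nef toric metrized divisor $\ol D$ over $K$ on a toric compactification of $\TT$.
\end{theorem}

As in Bilu's equidistribution theorem \cite{Bil97}, the only genericity required of $y$ is that its coordinates satisfy no short multiplicative relation.

Upper bounds for the height of the zero cycle go back to Maillot \cite{Mai00} and Sombra \cite{Som05}. Gualdi \cite{Gua18} expressed the height of a hypersurface through Ronkin functions. He conjectured a limit formula for the intersection of fixed hypersurfaces translated by a generic sequence of torsion points. This was proved in codimension two by Gualdi and Sombra \cite{GS23,GS24}, and in general by Destic, Hultberg and Szachniewicz \cite{DHS24}. In these results the subgroup $H$ is fixed. For varying $H$, the height on $Y\cap H$ was bounded by Bombieri, Masser and Zannier for curves \cite{BMZ99}, and by Habegger outside the anomalous locus \cite{Hab09}. However, the variety $Y=\prod_i\{P_i=0\}$ attached to \eqref{eq:system} coincides with its anomalous locus as soon as $n\ge2$, and the heights of the coordinates of $y$ can then grow at several different rates.

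The key point of our proof is to group the coordinates of $y$ according to these rates, and to regard $y$ as a point of a product. On this product we apply the variational method of Szpiro, Ullmo and Zhang \cite{SUZ97}, in the form given by Yuan \cite{Yua08}. The small sections that it provides depend on $H$ and may vanish at $y$. We differentiate them as in Vojta's method \cite{Voj91,Fal91}, and the product theorem shows that the cost of doing so is negligible. For the coordinates of bounded height, this rests on the field of definition of the sections and not on their height. Height inequalities of Vojta type on products are due to R\'emond \cite{Rem05} and were applied to tori by Maurin \cite{Mau08}. The use of Ax's work \cite{Ax71} to obtain the required positivity follows \cite{Hab09}, and that of ultrapowers is borrowed from the theory of globally valued fields of Ben Yaacov and Hrushovski, see \cite{DHS24}.

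To describe the exceptional sets in both theorems we need the Zilber-Pink conjecture for tori over $\Qb$, which we derive on the way (Corollary \ref{cor:ZP}). We claim no priority for it. Its abelian analogue is the subject of the preprint \cite{OAI26}, and \cite{ZP26} reports an announcement by Alp\"oge covering all mixed Shimura varieties. Neither is used here.

The plan is as follows. In \S\ref{sec:forms} we study logarithmic forms on subvarieties of tori, and in \S\ref{sec:heights} we collect what we need on toric heights. In \S\ref{sec:products} we estimate the heights of points on products, and in \S\ref{sec:relations} we apply these estimates to transverse varieties. The two theorems are proved in \S\ref{sec:proof}, and \S\ref{sec:examples} contains comparisons and the details of Example \ref{exm:1}.

\section{Logarithmic forms on subvarieties of tori}\label{sec:forms}

In this section we prove two lemmas on complex varieties. For a lattice $M$, we denote by $\TT_M$ the torus with characters $\chi^u$, $u\in M$, and we write $z^u=\chi^u(z)$. We use the following fact \cite[Lemma 4]{Ax71}:
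\begin{equation}\label{eq:ax}
\parbox{0.85\textwidth}{let $C$ be relatively algebraically closed in a field $\cK$ of characteristic zero, let $c_i\in C$ be linearly independent over $\QQ$, and let $g_i\in\cK^\times$. If $\sum_ic_i\,\mathrm{d}g_i/g_i=0$ in $\Omega_{\cK/C}$, then all the $g_i$ lie in $C$.}
\end{equation}

Let $Z_j\subset\TT_{M_j}$, $j=0,\dots,m$, be irreducible subvarieties. Set $Z=\prod_jZ_j$, $M=\bigoplus_jM_j$ and $\cK=\CC(Z)$. Consider the surjective $\cK$-linear map
\[
\omega\colon M_\cK\longrightarrow\Omega_{\cK/\CC},\qquad u\longmapsto\mathrm{d}\chi^u/\chi^u\quad(u\in M).
\]
Its kernel $\cN$ is the direct sum of the spaces $\cN\cap M_{j,\cK}$.

\begin{lemma}\label{lem:ax}
Let $U\subset M_\RR$ be a subspace. Set $W_j=\{u\in M_j\mid\omega(u)\in\omega(U_\cK)\}$ and $W=\bigoplus_jW_j$. Then
\[
\cN\cap U_\cK\subset W_\cK\quad\text{and}\quad\omega\big((U\cap W_\RR)_\cK\big)=\omega(W_\cK).
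\]
\end{lemma}

\begin{proof}
Both assertions follow once we know that $\mathcal R=\cN\cap(U+W_\RR)_\cK$ is contained in $W_\cK$. Let $\mathcal D$ be the space of $\CC$-derivations of $\cK$ that annihilate $\omega(U)$, and $C$ their common field of constants. For $u\in U+W_\RR$ the form $\omega(u)$ is closed and annihilated by $\mathcal D$, so its Lie derivatives along $\mathcal D$ vanish. Hence $\mathcal R$ is stable under the action of $\mathcal D$ on coefficients, and its reduced echelon basis has entries in $C$.

Let $\nu$ be a vector of this basis. Its component $\nu_j\in M_{j,C}$ lies in $\cN$. Write $\nu_j=\sum_ic_iu_i$ with $u_i\in M_j$ and with $c_i\in C$ linearly independent over $\QQ$. By \eqref{eq:ax}, each $\chi^{u_i}$ lies in $C$. Thus $\mathcal D$ annihilates $\omega(u_i)$, which means that $u_i\in W_j$.
\end{proof}

\begin{definition}
Let $X$ be an irreducible subvariety of dimension $d$ of a torus $\TT$. A \emph{corner} of $X$ is a smooth point of a birational model of $X$, with local parameters $\tau=(\tau_1,\dots,\tau_d)$, near which the map to $\TT$ is
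\[
c(\tau)\,\tau^\beta=c(\tau)\,\tau_1^{\beta_1}\cdots\tau_d^{\beta_d}.
\]
Here $c$ is a regular map to $\TT$ and the $\beta_i$ are linearly independent cocharacters. The subtorus that they generate is the \emph{torus of the corner}.
\end{definition}

\begin{lemma}\label{lem:corner}
Suppose that $X$ is defined over an algebraically closed subfield of $\CC$. Let $\eta$ be an invariant $d$-form on $\TT$ whose restriction to $X$ is nonzero. Then $X$ has a corner, defined over that subfield, on whose torus $\eta$ is nonzero.
\end{lemma}

\begin{proof}
Compactify the smooth locus $X^\circ$ by a simple normal crossings divisor. At a point where $d$ boundary components meet, the map to $\TT$ has the form $c(\tau)\tau^\beta$, and the iterated residue of $\eta$ is $\eta(\beta_1,\dots,\beta_d)$. Suppose that all these residues vanish. Then the class of $\eta$ in $H^d(X^\circ,\CC)$ has weight less than $2d$. This class comes from $H^d(\TT,\CC)$, which is pure of weight $2d$, and so it is zero by strictness \cite[2.3.5]{Del71}. Logarithmic forms inject into cohomology \cite[3.2.13]{Del71}, and therefore $\eta$ vanishes on $X$.
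\end{proof}

The lemma applies to one factor of a product at a time. Indeed, if an invariant form of top degree is nonzero on $X'\times X$, we can contract it with a basis of tangent vectors at a general point of $X'$. It follows that the form is nonzero on $X'\times T$, for the torus $T$ of some corner of $X$.

\section{Toric heights and small sections}\label{sec:heights}

In this section we fix our notation for toric heights, define the mean height, and give a lower bound for the height of a hypersurface.

A semipositive toric metrized divisor $\ol D$ over $K$ on a toric compactification of $\TT_M$ is given by a lattice polytope $\Delta\subset M_\RR$ and by concave functions $\psi_v$ on $M_\RR^\vee$ \cite{BPS14}. The difference between $\psi_v$ and $\min_{u\in\Delta}\langle u,\cdot\rangle$ is bounded, and it is zero for almost all $v$. It is zero for all $v$ in the case of $\ol D^{\mathrm{can}}$. Setting $\val_v=-\log|\cdot|_v$, we have
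\begin{equation}\label{eq:lip}
\h_{\ol D}(z)=-\sum_vn_v\psi_v(\val_vz),\qquad|\psi_v(\xi)-\psi_v(\xi')|\le\max_{u\in\Delta}|\langle u,\xi-\xi'\rangle|,
\end{equation}
where the sum is over the places of any finite extension of $K$ over which $z$ is defined. The divisor $\ol D$ is nef if and only if its roof functions $\vartheta_v=\psi_v^\vee$ satisfy $\sum_vn_v\vartheta_v\ge0$ \cite{BMPS16}. We denote by $\ol L_u$ the canonical divisor of the segment $[0,u]$, whose height function is $\h(z^u)$. We denote by $\ol O(t)$ the trivial divisor with $\psi_v=-t$ at the Archimedean places, whose height function is the constant $t$.

Let $Z\subset\TT_M$ be a geometrically irreducible subvariety of dimension $d$ over $K$. Intersection numbers are taken on the closure of $Z$ in a sufficiently fine toric compactification. Given nef toric metrized divisors $\ol D_1$ and $\ol D_2$, we say that $\ol D_1-\ol D_2$ is \emph{effective on $Z$ over $K$} if there are an integer $e\ge1$ and a nonzero $b\in K(Z)$, regular on the normalization of $Z$, with
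\begin{equation}\label{eq:small}
\log|b|_v\le e\,(\psi_{2,v}-\psi_{1,v})\circ\val_v\quad\text{for all }v.
\end{equation}
By the product formula, this implies that $\h_{\ol D_2}\le\h_{\ol D_1}$ on a dense open subset of $Z$. Yuan's theorem, applied to the normalization, states that
\begin{equation}\label{eq:yuan}
\ol D_1^{\,d+1}>(d+1)\,\ol D_1^{\,d}\,\ol D_2\quad\Longrightarrow\quad\ol D_1-\ol D_2\text{ is effective on $Z$ over $K$},
\end{equation}
see \cite[Theorem 2.2]{Yua08} and \cite[Theorem 5.2.2]{YZ}.

\begin{lemma}\label{lem:yuan}
Let $u_1,\dots,u_d\in M$ define a dominant map $Z\to\Gm^d$, and set $\ol L=\sum_i\ol L_{u_i}$. Let $\ol E$ be a nef toric metrized divisor with $L^{d-i}E^i\le c\,L^d$ for all $i$, and set $\mu=\ol L^d\ol E/L^d$. For $0<\eps<1$ there is an integer $N$, depending only on $d$, $c$ and $\eps$, such that
\[
N\ol L-\ol E+\ol O((1+\eps)\mu+t)\quad\text{and}\quad N\ol L+\ol E-\ol O((1-\eps)\mu-t)
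\]
are effective on $Z$ over $K$ for every $t>0$.
\end{lemma}

\begin{proof}
We have $\ol L^{d+1}=0$, because $\ol L$ is the inverse image of a canonical divisor on $(\mathbb P^1)^d$. Set $t'=(1+\eps)\mu+t$. For $\ol D_1=N\ol L+\ol O(t')$ and $\ol D_2=\ol E$,
\[
\ol D_1^{\,d+1}=(d+1)N^dL^d\,t',\qquad\ol D_1^{\,d}\,\ol D_2\le N^dL^d(\mu+dct'/N).
\]
For $\ol D_1=N\ol L+\ol E+\ol O(t)$ and $\ol D_2=\ol O((1-\eps)\mu)$,
\[
\ol D_1^{\,d+1}>(d+1)N^dL^d\mu,\qquad\ol D_1^{\,d}\,\ol D_2\le N^dL^d(1-\eps)(1+2^dc/N)\mu.
\]
In both cases \eqref{eq:yuan} applies when $N$ is large.
\end{proof}

\begin{definition}\label{def:mean}
Let $Y\subset\TT_M$ be irreducible of dimension $k$, and $H$ an algebraic subgroup of codimension $k$ such that $Y\to\TT_M/H$ is dominant. Let $u_1,\dots,u_k$ be a basis of the characters that are trivial on $H$, and set $\ol L=\sum_i\ol L_{u_i}$. The \emph{mean height} is $\mu_H(\ol D)=\ol L^k\ol D/L^k$, computed on $Y$.
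\end{definition}

A sequence in $Y(\Qb)$ is \emph{generic} if it eventually leaves every proper closed subset. For fixed $H$ and $\ol D$, Lemma \ref{lem:yuan} gives the well-known fact that
\begin{equation}\label{eq:limit}
\h_{\ol D}(y_l)\longrightarrow\mu_H(\ol D)
\end{equation}
for every generic sequence $(y_l)$ in $Y$ with torsion images in $\TT_M/H$. In particular, $\mu_H$ depends only on the identity component of $H$.

For a nef toric metrized divisor $\ol D_0$ over $K$ on a compactification of $\Gm^n$, with roof functions $\vartheta_{0,v}$, we set $I(\ol D_0)=\sum_vn_v\MI(\vartheta_{0,v},\vartheta_{1,v},\dots,\vartheta_{n,v})$.

\begin{proposition}\label{prop:MI}
With notation as in \S\ref{sec:intro}, let $Y=\prod_i\{P_i=0\}\subset\Gm^r$. Suppose that $A$ is surjective, and choose a splitting $\Gm^r=H\times\Gm^{r-n}$, where $H\simeq\Gm^n$ is the subtorus defined by $\ker A$. Then $Y\to\Gm^r/H$ has degree $\MV(\Delta_1,\dots,\Delta_n)$. If this degree is nonzero, the inverse image of $\ol D_0$ has mean height $I(\ol D_0)/\MV(\Delta_1,\dots,\Delta_n)$.
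\end{proposition}

\begin{proof}
Let $u_1,\dots,u_{r-n}$ be a basis of $\ker A$. Translate the $r$ hypersurfaces $P_i=0$ and $\chi^{u_i}=1$ by a generic sequence of torsion points of $(\Gm^r)^r$. Their intersection is a torsion translate of the fiber of $Y\to\Gm^r/H$ over a generic torsion point. Its degree is eventually the mixed volume of the Newton polytopes of the $P_i$ and of the segments $[0,u_i]$. By \cite[Theorem 1.1]{DHS24}, its height tends to
\[
\sum_vn_v\MI\big(\vartheta_{0,v},\rho_{P_1,v}^\vee,\dots,\rho_{P_n,v}^\vee,0|_{[0,u_1]},\dots,0|_{[0,u_{r-n}]}\big).
\]
In a mixed volume or a mixed integral, the segments can be removed if the other arguments are replaced by their direct images under $A$, see \cite[\S1]{Gua18}. The direct image of $\rho_{P_i,v}^\vee$ is $\vartheta_{i,v}$ \cite[Proposition 2.3.8]{BPS14}. The statement now follows from \eqref{eq:limit}.
\end{proof}

For a nonzero $F\in K[w_0^{\pm1},\dots,w_d^{\pm1}]$, set $\h(F)=-\sum_vn_v\rho_{F,v}(0)$. This is the intersection number of the canonical divisors of the $d+1$ coordinates on the cycle $\operatorname{div}(F)$ \cite[\S7.2]{Mai00}. On $(\CC^\times)^{d+1}$, set $\ell_i=\log|w_i|$ and
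\[
\sigma=\sum_{i=0}^d(-1)^i\ell_i\bigwedge_{i'\ne i}\frac{\mathrm{d}w_{i'}}{w_{i'}},\qquad\Theta=\frac{(\sqrt{-1})^{d^2}\sigma\wedge\ol\sigma}{\|\ell\|^{d+1}}.
\]
The form $\Theta$ is positive. We set $\Theta=0$ where $\ell=0$.

\begin{lemma}\label{lem:mahler}
There is $c_d>0$ such that, for every initial form $F^0$ of $F$,
\[
\h(F)\ge\h(F^0)\ge\frac{c_d}{[K:\QQ]}\int_{\operatorname{div}(F^0)}\Theta.
\]
\end{lemma}

\begin{proof}
Set $g_v(\xi)=-\rho_{F,v}(-\xi)$. Given a direction $\xi$, let $F^\xi$ be the sum of the terms of $F$ whose exponents maximize $\xi$, and let $a$ be this maximum. The function $t\mapsto g_v(t\xi)-ta$ is convex and bounded for $t\ge0$. Hence it decreases from $-\rho_{F,v}(0)$ to its limit $-\rho_{F^\xi,v}(0)$, which proves the first inequality.

For the second we may assume that $F=F^0$. For almost all $\xi$ the form $F^\xi$ is a monomial, and so $\h(F^\xi)=0$. Keeping only the decrease at the place $v$ given by $K\subset\CC$, we get $\h(F)\ge n_v\int_0^\infty t\,\partial_t^2g_v(t\xi)\,\mathrm{d}t$. The average of this integral over the unit sphere is a positive constant times the mass on $\RR^{d+1}\setminus\{0\}$ of the measure
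\[
\|\ell\|^{-d-1}\sum_{i,i'}\ell_i\ell_{i'}\,\partial_i\partial_{i'}g_v(\ell).
\]
Up to a positive constant, this mass is $\int\mathrm{dd}^c(g_v\circ\ell)\wedge\Theta$. By the Poincar\'e-Lelong formula, $\mathrm{dd}^c(g_v\circ\ell)$ is the average of the current $\operatorname{div}(F)$ under the compact torus. Since $\Theta$ is invariant under this torus, the result follows.
\end{proof}

\section{Heights of points on products}\label{sec:products}

In this section we establish the Diophantine estimates on which the rest of the paper depends.

Fix a nonprincipal ultrafilter on $\mathbb N$. From now on, points and real parameters depend on an index $l\in\mathbb N$, which we omit. Assertions are understood to hold for $l$ in a set of the ultrafilter. Limits and the symbols $O$, $o$ and $\asymp$ are taken along it, and \emph{fixed} means independent of $l$.

The ultrapower $\FF$ of $\Qb$ is an algebraically closed field. To apply \S\ref{sec:forms} to varieties over $\FF$, we choose an isomorphism $\FF\simeq\CC$ over $\Qb$. A finite collection of varieties and maps over $\FF$ is defined over a finitely generated subring. It therefore specializes, for almost every $l$, to a collection over $\Qb$ with the same constructible properties, and we denote both by the same letters. The \emph{locus} of a point over an algebraically closed subfield of $\FF$ is the smallest closed subset defined over that subfield that contains it.

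Let $M_0,\dots,M_m$ be fixed lattices and $M=\bigoplus_jM_j$. Consider a point $z=(z_j)\in\prod_j\TT_{M_j}(\FF)$ and real numbers $s_j$ such that
\[
s_0=1,\qquad s_{j-1}=o(s_j),\qquad\h(z_j)=O(s_j).
\]
We work in either of two settings.
\begin{enumerate}
\item[(I)] We have $M_0=0$, and $\FF_j$ consists of the elements of $\FF$ of height $o(s_j)$, for $j\ge1$.
\item[(II)] $\FF_j$ consists of the elements of height $O(s_j)$ in the subfield $\BB\subset\FF$ of the elements of bounded degree over $\QQ$.
\end{enumerate}
In both settings $\FF_j$ is an algebraically closed field. Let $Z_j$ be the locus of $z_j$ over $\FF_j$ and $d_j$ its dimension. Set $Z=\prod_jZ_j$ and $d=\sum_jd_j$, and let $\cK$, $\omega$ and $\cN$ be as in \S\ref{sec:forms}.

\begin{lemma}\label{lem:B}
In setting \textup{(II)}, we have $\FF_0=\Qb$, and $Z_j$ is the locus of $z_j$ over $\BB$.
\end{lemma}

\begin{proof}
The first assertion is Northcott's theorem. For the second, note that $\BB$ is the algebraic closure of the ultrapower of $\QQ$. For each $l$, the space of polynomials over $\QQ$ of a given degree that vanish at $z_j$ is cut out, after extending scalars, by a bounded number of conjugates of $z_j$. By Cramer's rule, its reduced echelon basis has entries of height $O(s_j)$. Hence the ideal of $z_j$ over the ultrapower of $\QQ$ has generators with coefficients in $\FF_j$. The irreducible components of its zero set are then defined over $\FF_j$ as well.
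\end{proof}

For $u\in M_\RR$, set $\h(z^u)=\frac12\sum_vn_v|\langle u,\val_vz\rangle|$. The seminorms $u\mapsto\h(z^{(u_j/s_j)_j})$ on $M_\RR$ are uniformly bounded, and so they converge uniformly on compact sets. We denote the kernel of their limit by
\[
U\subset M_\RR.
\]
Let $S$ be any parameter with $s_m=o(S)$. Set $a_j=S/s_j$ and $\delta=\prod_ja_j^{d_j}$. For a fixed $u\in M_\RR$, let $\wt u\in M$ be a lattice point nearest to $(a_ju_j)_j$. Then
\begin{equation}\label{eq:U}
u\in U\iff\h(z^{\wt u})=o(S).
\end{equation}
A nef toric metrized divisor is \emph{admissible} if the $j$-th components of the points of its polytope are $O(a_j)$. In the rest of this section the number field $K$ may depend on $l$. It is large enough for $Z$ and all divisors to be defined over it, and in setting (II) it is required to have bounded degree.

We use Faltings' product theorem \cite[\S3]{Fal91} in the following form, which is contained in the corollary to the main theorems of \cite{Eve95}. The case of a single group of variables is obtained by adding a dummy group.

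\begin{theorem}\label{thm:product}
Given groups of variables $t_1,\dots,t_p$ and $\eta>0$, there is $c$ with the following property. Let $G\ne0$ be a polynomial over a number field $K$, of projective height $h$ and of degree at most $q_j$ in $t_j$, where $q_j\ge c\,q_{j+1}$ and $q_p\ge c$. Suppose that all multi-indices $\kappa$ occurring in the Taylor expansion of $G$ at an algebraic point satisfy $\sum_j|\kappa_j|/q_j\ge\eta$. Then for some $j$ this point is a zero of a nonzero polynomial in $t_j$ of degree at most $c$ and height at most $c(q_1+h)/q_j$, with coefficients in an extension of $K$ of degree at most $c$.
\end{theorem}

\begin{proposition}\label{prop:vojta}
Let $\ol D_1$ and $\ol D_2$ be admissible, with $\ol D_1-\ol D_2$ effective on $Z$ over $K$. In setting \textup{(I)}, suppose also that $\h_{\ol D_1}(1)=o(S)$. Then
\[
\h_{\ol D_2}(z)\le\h_{\ol D_1}(z)+o(S).
\]
\end{proposition}

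\begin{proof}
Let $b$ and $e$ be as in \eqref{eq:small}, and set $\psi_v=\psi_{2,v}-\psi_{1,v}$. Among the coordinates of $\TT_{M_j}$, choose a transcendence basis $t_j$ of $\FF_j(Z_j)$. Since $z_j$ is a generic point of $Z_j$, the map $t=(t_j)\colon Z\to\mathbb A^d$ is \'etale at $z$. Expand $b=\sum_\kappa b_\kappa\theta^\kappa$ in the local parameters $\theta=t-t(z)$.

We first show that there is $\kappa$ with
\begin{equation}\label{eq:index}
b_\kappa\ne0\quad\text{and}\quad\sum_js_j|\kappa_j|=o(eS).
\end{equation}
Choose a nonzero $g_j\in\FF_j[t_j]$ such that $g_j\chi$ and $g_j\chi^{-1}$ are integral over $\FF_j[t_j]$ for each coordinate $\chi$ of $Z_j$. We may assume that $g_j$ and the equations of integral dependence are defined over $K$. These equations give a fixed integer $c$ and numbers $\gamma_{j,v}\ge0$ such that
\begin{equation}\label{eq:integral}
\|\val_vp\|_\infty\le\gamma_{j,v}+c\log^+\|t_j(p)\|_v-\log|g_j(t_j(p))|_v
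\end{equation}
for all $v$-adic points $p$ of $Z_j$. In setting (I) we have $\sum_vn_v\gamma_{j,v}=o(s_j)$. By \eqref{eq:lip}, \eqref{eq:small} and \eqref{eq:integral}, there are integers $q_j\asymp ea_j$ such that the nonzero function
\[
G=\prod_jg_j^{q_j}\cdot\operatorname{Norm}_{K(Z)/K(t)}(b)
\]
satisfies, for every $v$,
\[
\log|G|_v\le\deg(t)\,e\,\psi_v(0)+\sum_jq_j\big(\gamma_{j,v}+c\log^+\|t_j\|_v\big).
\]
Hence $G$ is a polynomial of degree at most $cq_j$ in $t_j$. In setting (I), its height and these degrees are $o(eS)$. Moreover $b$ divides $G$ in the local ring at $z$, because $b$ is integral over $K[t,1/\prod_jg_j]$ and the $g_j$ do not vanish at $z$.

Suppose that \eqref{eq:index} fails. Then Theorem \ref{thm:product} applies to $G$ and to the groups with $d_j\ge1$, for a fixed $\eta>0$. For some $j$ it gives a nonzero polynomial of bounded degree vanishing at $t_j(z)$. This polynomial has height $o(s_j)$ in setting (I), and has coefficients in $\BB$ in setting (II). But the coordinates of $t_j(z)$ are algebraically independent over $\FF_j$, and in setting (II) also over $\BB$ by Lemma \ref{lem:B}. This proves \eqref{eq:index}.

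We now estimate $b_\kappa$, enlarging $K$ so that $z$ is defined over it. Write a coordinate of $Z_j$ as $\chi=\chi(z)(1+\varphi(\theta_j))$. Its minimal equation over $\FF_j(t_j)$ can be put in the form $\varphi=Q(\theta_j,\varphi)$. Here $Q$ has fixed degree, its coefficients have height $O(s_j)$, and both $Q$ and $\partial Q/\partial\varphi$ vanish at the origin. Set $\lambda_v=\max(1,|Q|_v)$. After rescaling $\theta_j$ by $\lambda_v^2$ and $\varphi$ by $\lambda_v$, all coefficients have absolute value at most one. By the method of majorants, there are therefore $R_{j,v}\ge1$ with $\sum_vn_v\log R_{j,v}=O(s_j)$ such that $\varphi$ converges for $\|\theta_j\|_v<1/R_{j,v}$, and satisfies $|\varphi|_v\le R_{j,v}\|\theta_j\|_v$ there.

Fix $0<\eta<1/2$. At a non-Archimedean place, $\val_v$ is constant on the open polydisc of radii $1/R_{j,v}$. At an Archimedean place, $\psi_v\circ\val_v$ varies by $O(\eta S)$ on the polydisc of radii $\eta/R_{j,v}$, by \eqref{eq:lip}. Cauchy's inequality gives
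\[
\log|b_\kappa|_v\le e\,\psi_v(\val_vz)+\sum_j|\kappa_j|\log R_{j,v},
\]
with the additional term $O(\eta eS)+|\kappa|\log(1/\eta)$ if $v$ is Archimedean. By the product formula and \eqref{eq:index},
\[
0\le\h_{\ol D_1}(z)-\h_{\ol D_2}(z)+O(\eta S)+o(S).
\]
The implied constant does not depend on $\eta$, and the result follows.
\end{proof}

\begin{corollary}\label{cor:vojta}
Let $u_1,\dots,u_d\in U$ be such that $\omega(u_1)\wedge\dots\wedge\omega(u_d)\ne0$, and set $\ol L=\sum_i\ol L_{\wt u_i}$. Then $L^d\asymp\delta$. In setting \textup{(I)} we have $U=M_\RR$. In setting \textup{(II)}, every admissible $\ol E$ satisfies
\[
\h_{\ol E}(z)=(1+o(1))\,\frac{\ol L^d\ol E}{L^d}+o(S).
\]
\end{corollary}

\begin{proof}
Compare the polytopes with products of simplices of sizes $O(a_j)$. The multiprojective B\'ezout theorem shows that all geometric intersection numbers of admissible divisors on $Z$ are $O(\delta)$.

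By Lemma \ref{lem:corner}, there are corners of the $Z_j$ whose cocharacters $\beta_1,\dots,\beta_d$ satisfy $\det\langle u_i,\beta_{i'}\rangle\ne0$. Near the product of these corners, each $\chi^{\wt u_i}$ is a monomial times a unit. Hence the map $Z\to\Gm^d$ given by these characters has degree at least $|\det\langle\wt u_i,\beta_{i'}\rangle|\asymp\delta$. Thus $L^d\asymp\delta$, and Lemma \ref{lem:yuan} applies with $t=1$ and a fixed $N$ for each fixed $\eps$. By \eqref{eq:U} we have $\h_{\ol L}(z)=o(S)$. In setting (II) the result now follows from Proposition \ref{prop:vojta}.

In setting (I), let $u\in M_\RR$ and $\ol E=\ol L_{\wt u}$. The points $p\in Z(\Qb)$ such that $t(p)$ is torsion and no $g_j$ vanishes are dense, and they satisfy $\h(p_j)=o(s_j)$ uniformly, by \eqref{eq:integral}. Their heights for $\ol L+\ol E$ are then $o(S)$. Applying \eqref{eq:yuan} with $\ol D_2$ constant, we get $(\ol L+\ol E)^{d+1}=o(S\delta)$, and so $\ol L^d\ol E/L^d=o(S)$. Proposition \ref{prop:vojta} therefore applies to the first divisor of Lemma \ref{lem:yuan}. It gives $\h_{\ol E}(z)=o(S)$, that is, $u\in U$.
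\end{proof}

\begin{proposition}\label{prop:bottom}
In setting \textup{(II)}, suppose that $Z_0$ is transverse. Then every element of $\cN\cap U_\cK$ has zero component in $M_{0,\cK}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:ax} we may replace the $M_j$ by the $W_j$, and the $z_j$ and $Z_j$ by their images. So we can choose $u_1,\dots,u_d$ as in Corollary \ref{cor:vojta}. Given $u_0\in U$, set $\eta_i=\bigwedge_{i'\ne i}\omega(u_{i'})$ for $i=0,\dots,d$. As $u_0$ varies, the vectors $\sum_i(-1)^i(\eta_i/\eta_0)u_i$ span $\cN\cap U_\cK$, by Cramer's rule. Suppose that one of them has a nonzero component in $M_{0,\cK}$.

Let $w\colon Z\to\Gm^{d+1}$ be the map given by $\wt u_0,\dots,\wt u_d$, and $F$ an equation of the cycle $w_*Z$. By \eqref{eq:U} and Corollary \ref{cor:vojta},
\begin{equation}\label{eq:hF}
\h(F)=\ol L_{\wt u_0}\cdots\ol L_{\wt u_d}\le\ol L^d\,\ol L_{\wt u_0}=o(S\delta).
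\end{equation}
We will contradict this estimate.

By Lemma \ref{lem:corner}, the $Z_j$ with $j\ge1$ have corners $c_j(\tau_j)\tau_j^{\beta_j}$ over $\FF_j$ with the following property: if $T$ is the product of their tori, then the $M_0$-component of $\sum_i(-1)^i\eta_iu_i$ is nonzero on $Z_0\times T$. The coordinates of $c_j(0)$ have bounded degree and height $O(s_j)$. Hence the vector $(\log|c_j(0)|/s_j)_{j\ge1}$ has a finite limit $\gamma$.

Fix a relatively compact coordinate ball $V$ in the smooth locus of $Z_0(\CC)$, and let $\mathcal B$ be the set of complex $\tau$ with $\|\log|\tau_j|\|\le s_j$ for all $j\ge 1$. For each $l$ and small $\epsilon$, define on $V\times\mathcal B$ the map
\[
\iota_\epsilon(p,\tau)=\big(p,(c_j(\epsilon\tau_j)\,\tau_j^{\beta_j})_{j\ge1}\big).
\]
For $\epsilon\ne0$ it is generically injective, with image in the translate of $Z$ by the value at $\epsilon$ of a one-parameter subgroup. So $w\circ\iota_\epsilon$ parametrizes a part of the corresponding translate of $\operatorname{div}(F)$. As $\epsilon\to0$, these translates converge as currents to the divisor of an initial form of $F$, and $\iota_\epsilon$ converges to $\iota_0$. Since $[K:\QQ]$ is bounded, Lemma \ref{lem:mahler} gives
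\begin{equation}\label{eq:int}
\int_{V\times\mathcal B}(w\circ\iota_0)^*\Theta=O(\h(F)).
\end{equation}

Write $\iota_0^*\eta_i=D_i(p)\,\mathrm{d}p\wedge\mathrm{d}\tau/\tau$ and $\nu(p)=\sum_i(-1)^iD_i(p)u_i$. This holomorphic vector is conormal to $Z_0\times T$, so it annihilates the Lie algebra of $T$. Its component $\nu_0$ is not identically zero. Uniformly on $V\times\mathcal B$,
\[
\ell_i=S\big(\langle u_i,(\log|p|,\gamma)+\xi\rangle+o(1)\big),\qquad
\bigwedge_{i'\ne i}\frac{\mathrm{d}w_{i'}}{w_{i'}}=\delta\,(D_i(p)+o(1))\,\mathrm{d}p\wedge\frac{\mathrm{d}\tau}{\tau},
\]
where $\xi=\xi(\tau)$ is a bounded element of the Lie algebra of $T$. Hence $\|\ell\|=O(S)$ and
\[
\sigma=S\delta\,(\phi(p)+o(1))\,\mathrm{d}p\wedge\frac{\mathrm{d}\tau}{\tau},\qquad\text{where }\phi(p)=\langle\nu(p),(\log|p|,\gamma)\rangle.
\]
The Haar volume of $\mathcal B$ is of the order of $\prod_js_j^{d_j}=S^d/\delta$. Therefore the integral in \eqref{eq:int} is at least a positive constant times $S\delta\,(\int_V|\phi|^2+o(1))$. By \eqref{eq:hF}, the fixed function $\phi$ vanishes.

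Applying $\ol\partial$, we get $\langle\nu_0(p),\ol{\mathrm{d}\log q}\rangle=0$ for $q=p$. This expression is holomorphic in $p$ and antiholomorphic in $q$, and so it vanishes for all $p,q\in V$. Thus $\ol{\nu_0(p)}$ is a relation with constant coefficients among the forms $\mathrm{d}\chi/\chi$ on $Z_0$. As $Z_0$ is transverse, \eqref{eq:ax} gives $\nu_0(p)=0$ for all $p$, which is a contradiction.
\end{proof}

\section{Multiplicative relations on transverse varieties}\label{sec:relations}

In this section we show that the multiplicative relations of a generic point determine the orders of magnitude of its heights.

Let $Y\subset\TT_M$ be a fixed transverse subvariety of dimension $k$. Let $y\in Y(\FF)$ be \emph{generic}, in the sense that its locus over $\Qb$ is $Y$. Let $\Lambda\subset M$ be a sublattice depending on $l$, such that $y^u$ is a root of unity for all $u\in\Lambda$.

The sets $\{u\in M\mid\h(y^u)=O(s)\}$, for parameters $s\ge1$, form a chain of saturated sublattices. We thus obtain a fixed flag $M_0\subsetneq\dots\subsetneq M_m=M$ and integer \emph{scales} $s_j$, with $s_0=1$ and $s_{j-1}=o(s_j)$, such that
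\[
\h(y^u)=O(1)\quad\text{for }u\in M_0,\qquad\h(y^u)\asymp s_j\quad\text{for }u\in M_j\setminus M_{j-1},\ j\ge1.
\]
Let $z_j$ be the image of $y$ in $\TT_{M_j}$. We apply \S\ref{sec:products} to $z=(z_j)$, so that $U$ is a subspace of the external direct sum $\bigoplus_jM_{j,\RR}$. Set $M_{-1}=0$ and $W^-=\bigoplus_jM_{j-1}$. Then $W^-\subset U$.

Choose a basis $e_1,\dots,e_r$ of $M_\QQ$ adapted to the flag, and let $s(i)$ be the scale of $e_i$. This identifies $\bigoplus_jM_{j,\RR}/W^-_\RR$ with $\RR^r$. Let $\ol\Lambda$ be the limit of $\operatorname{diag}(s(i))\Lambda_\RR$ in the Grassmannian of $\RR^r$. By the definition of $U$,
\begin{equation}\label{eq:incl}
\ol\Lambda\subset U/W^-_\RR.
\end{equation}
For sublattices $M''\subset M'$ of $M$, let $\td(M'/M'')$ be the transcendence degree of $\Qb(y^{M'})$ over $\Qb(y^{M''})$, and define $\td_\BB$ in the same way with $\BB$ in place of $\Qb$. For $W=\bigoplus_jW_j$ with $M_{j-1}\subset W_j\subset M_j$, set
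\[
\lambda(W)=\dim\big((U\cap W_\RR)/W^-_\RR\big),\qquad\td(W)=\sum_j\td(W_j/M_{j-1}).
\]

\begin{theorem}\label{thm:structure}
Suppose that $\rk\Lambda\ge k$. Then
\begin{enumerate}
\item\label{it:1} $\rk\Lambda=k$ and $\ol\Lambda=U/W^-_\RR$;
\item\label{it:2} in setting \textup{(II)}, each $Z_j$ is the closure of the image of $Y$, and $\omega(U_\cK)=\Omega_{\cK/\CC}$;
\item\label{it:3} $\lambda(W)\le\td(W)$ for all $W$, and this inequality is strict if $W_0=0$ and $W\ne W^-$.
\end{enumerate}
\end{theorem}

\begin{proof}
We start with the strict inequality. Let $W_0=0$ and $W\ne W^-$, and consider setting (I) for the images of $y$ in the tori $\TT_{W_j}$. The characters in $M_{j-1}$ are constant on the $j$-th locus, and so the product of these loci has dimension at most $\td(W)$. Lemma \ref{lem:ax} attaches to $U\cap W_\RR$ a sublattice $W'=\bigoplus_jW_j'$ between $W^-$ and $W$. Corollary \ref{cor:vojta} applies to the images of $y$ in the tori $\TT_{W'_j}$ and gives $W'\subset U$. By the definition of the flag, this forces $W'=W^-$. Hence the span of $\omega(U\cap W_\RR)$ has dimension $\lambda(W)$. This span is not the whole cotangent space, because $W'\ne W$. Thus $\lambda(W)<\td(W)$.

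Now consider setting (II) for $z$. By Lemma \ref{lem:B}, the variety $Z_0$ is the closure of the image of $Y$, so it is transverse. Set $U^+=U\cap\bigoplus_{j\ge1}M_{j,\RR}$, and let $W$ be the sublattice that Lemma \ref{lem:ax} attaches to $U^+$. It contains $W^-$, and $W_0=0$ by transversality. By Proposition \ref{prop:bottom}, we have $\cN\cap U_\cK=\cN\cap U^+_\cK\subset W_\cK$. Together with the second assertion of Lemma \ref{lem:ax}, this shows that the map
\begin{equation}\label{eq:inj}
\big(U/(U\cap W_\RR)\big)_\cK\longrightarrow\Omega_{\cK/\CC}/\omega(W_\cK)
\end{equation}
is injective. Using \eqref{eq:incl} and Lemma \ref{lem:B}, we obtain
\[
k\le\rk\Lambda\le\dim(U/W^-_\RR)\le\lambda(W)+\sum_j\td_\BB(M_j/W_j)\le\lambda(W)+k-\td(W).
\]
By the first paragraph, $W=W^-$, and all these inequalities are equalities. This proves \eqref{it:1}. It also shows that $y$ has transcendence degree $k$ over $\BB$ and that \eqref{eq:inj} is bijective, which proves \eqref{it:2}. The remaining inequality in \eqref{it:3} follows by restricting the injective map \eqref{eq:inj}.
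\end{proof}

The next statement follows by passing to a power of the variety, as in the usual deduction of the Mordell-Lang conjecture from that of Zilber and Pink.

\begin{corollary}\label{cor:ZP}
Let $X$ be an irreducible subvariety of a torus over $\Qb$ that lies in no proper algebraic subgroup. The points of $X$ that lie in algebraic subgroups of codimension greater than $\dim X$ are not dense in $X$.
\end{corollary}

\begin{proof}
In suitable coordinates $X=X'\times\{\gamma\}$, where $X'$ is transverse and $\gamma\in\Gm^p$ has multiplicatively independent coordinates. Suppose that the points in question are dense, and take $q=p+1$ of them, say $(x_i,\gamma)$. Their relations generate a group of relations of rank at least $q(\dim X+1)$ among the coordinates of $x_1,\dots,x_q$ and $\gamma$, because $\gamma$ alone satisfies none. Those that do not involve $\gamma$ have rank at least $q\dim X+1$. The tuples $(x_1,\dots,x_q)$ are dense in the transverse variety $(X')^q$. A generic sequence of them contradicts Theorem \ref{thm:structure}\eqref{it:1}.
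\end{proof}

\begin{proposition}\label{prop:scales}
Suppose that $\rk\Lambda=k$. Let $y'$ be another generic point of $Y$ such that $y'^u$ is a root of unity for all $u\in\Lambda$. Then $y$ and $y'$ have the same flag and, up to bounded factors, the same scales.
\end{proposition}

\begin{proof}
We mark with a prime the objects attached to $y'$. Choose $e_1,\dots,e_r\in M$ adapted to both flags, and set $t(i)=s'(i)/s(i)$. By symmetry, it is enough to show that $t(i)=O(1)$ for all $i$. There is a chain
\[
\emptyset=Q_0\subsetneq Q_1\subsetneq\dots\subsetneq Q_p=\{1,\dots,r\}
\]
such that $t(i)\asymp t_a$ on $Q_a\setminus Q_{a-1}$, with $t_{a+1}=o(t_a)$. Suppose that $t_1\to\infty$. For a set of indices $Q$, put $\td(Q)=\td(W)$, where $W_j$ is generated by $M_{j-1}$ and by the $e_i\in M_j$ with $i\in Q$. We claim that
\begin{equation}\label{eq:matroid}
\td'(Q_a)+\td(Q_a^c)\le k.
\end{equation}

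Identify each index $i$ with the function $\chi^{e_i}$ on $Y$. For each $j$, choose among the $i\in Q_a^c$ with $s(i)=s_j$ a transcendence basis over the characters in $M_{j-1}$. Do the same in $Q_a$, using the other flag. The number of chosen functions is the left-hand side of \eqref{eq:matroid}, so it suffices to show that they are algebraically independent.

Let $C$ be a minimal dependent subset. If $C$ meets $Q_a$, take $i'\in C\cap Q_a$ with $s'(i')$ maximal. It is algebraic over the rest of $C$, and so there must be $i_1\in C\cap Q_a^c$ with $s'(i_1)\ge s'(i')$. Likewise, if $C$ meets $Q_a^c$ and $i\in C\cap Q_a^c$ has $s(i)$ maximal, there is $i_2\in C\cap Q_a$ with $s(i_2)\ge s(i)$. Hence $C$ meets both sets, and we have $s'(i_1)\ge s'(i_2)$ and $s(i_2)\ge s(i_1)$. This gives $t(i_1)\ge t(i_2)$, whereas $t(i_1)=o(t(i_2))$. The claim follows.

Select coordinates greedily along the chain of the $Q_a$ for $\ol\Lambda$, and along the chain of their complements for $\ol\Lambda'$. We obtain $k$-element sets $J$ and $J'$, indexing nonzero Pl\"ucker coordinates of $\ol\Lambda$ and $\ol\Lambda'$ respectively, such that for all $a$
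\[
\#(J\cap Q_a)=k-\dim(\ol\Lambda\cap\RR^{Q_a^c}),\qquad\#(J'\cap Q_a)=\dim(\ol\Lambda'\cap\RR^{Q_a}).
\]
By Theorem \ref{thm:structure}\eqref{it:3} and \eqref{eq:matroid}, we have $\#(J'\cap Q_a)\le\#(J\cap Q_a)$. The inequality is strict for $a=1$, because $s'(i)\to\infty$ on $Q_1$. Hence $p>1$ and $t(J')=o(t(J))$, where we write $t(J)=\prod_{i\in J}t(i)$, and similarly for $s$ and $s'$.

On the other hand, let $\pi_J$ and $\pi_{J'}$ be the corresponding Pl\"ucker coordinates of $\Lambda$. By the choice of $J$ and $J'$, they are nonzero and satisfy
\[
\pi_{J'}s(J')=O(\pi_Js(J)),\qquad\pi_Js'(J)=O(\pi_{J'}s'(J')).
\]
Multiplying these estimates gives $t(J)=O(t(J'))$, a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:proof}

We prove the general statement first, by comparing the given point with one whose height is known from \eqref{eq:limit}.

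\begin{proof}[Proof of Theorem \ref{thm:2}]
Write $\TT=\TT_M$ and $k=\dim Y$. If the theorem fails, there is a sequence of counterexamples in which $y$ avoids every fixed proper algebraic subgroup. Let $\Lambda$ be the lattice of characters that are trivial on $H$. By Corollary \ref{cor:ZP}, the locus of $y$ over $\Qb$ has dimension at least $k$. Hence $y$ is generic, and $\rk\Lambda=k$ by Theorem \ref{thm:structure}. Enumerate the proper closed subsets of $Y$.

Suppose that $Y\to\TT/H$ is not dominant. Then $y$ lies on a component of $Y\cap H$ of positive dimension. On this component, the points with $k+1$ independent multiplicative relations are dense. For each $l$, choose such a point avoiding those among the first $l$ closed subsets that do not contain $y$. This gives a generic point contradicting Theorem \ref{thm:structure}\eqref{it:1}.

So the map is dominant, and the inequality of the theorem fails for some $\ol D$, with polytope $\Delta$. By \eqref{eq:limit}, for each $l$ we can choose $y'\in Y(\Qb)$ outside the first $l$ closed subsets, with torsion image in $\TT/H$, and such that
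\begin{equation}\label{eq:contra}
|\h_{\ol D}(y)-\h_{\ol D}(y')|>\eps\,(\h_{\ol D}(y')+\h_\Delta(y')).
\end{equation}
By Proposition \ref{prop:scales}, we can use the same flag and scales for $y$ and $y'$. By Theorem \ref{thm:structure}, they then have the same space $U$, and the same variety $Z$ in setting (II).

Take a basis of $M$ adapted to the flag, and give $M_\RR$ the norm $\|u\|^2=\sum_is(i)^2u_i^2$. Let $\operatorname{pr}$ be the orthogonal projection with kernel $\Lambda_\RR$, which is defined over $\QQ$. Its transpose fixes $\val_vy$ and $\val_vy'$. Replace the $\psi_v$ by $N\psi_v\circ\operatorname{pr}^\vee$, for a sufficiently divisible integer $N$. The new divisor has polytope $N\operatorname{pr}(\Delta)$, and all heights in \eqref{eq:contra} are multiplied by $N$. It is nef, because its roof functions are rescaled direct images of the old ones. After a translation, we may thus assume that $\Delta$ contains $0$ and is orthogonal to $\Lambda$.

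Set $S=\max_{u\in\Delta}\|u\|$. It is nonzero by \eqref{eq:contra}, and taking $N$ large we get $s_m=o(S)$. Let $u$ be a vertex with $\|u\|=S$. The limit of $\operatorname{diag}(s(i))u/S$ is a unit vector orthogonal to $\ol\Lambda=U/W^-_\RR$. Therefore
\[
S=O(\h(y'^u))=O(\h_\Delta(y')).
\]
The chosen basis defines a homomorphism $\prod_j\TT_{M_j}\to\TT$ sending $z$ to $y$ and $z'$ to $y'$. The inverse image $\ol E$ of $\ol D$ is admissible. By Theorem \ref{thm:structure}\eqref{it:2}, Corollary \ref{cor:vojta} applies to $z$ and to $z'$ with the same $Z$, $\ol L$ and $\ol E$. It gives
\[
\h_{\ol D}(y)=(1+o(1))\h_{\ol D}(y')+o(S),
\]
which contradicts \eqref{eq:contra}.
\end{proof}

For systems of equations, this gives a statement that holds for arbitrary exponents, torsion twists and nef metrics.

\begin{corollary}\label{cor:strict}
Given $P_1,\dots,P_n$ as in \S\ref{sec:intro} and $\eps>0$, there is $B'$ with the following property. Take any exponents $m_{i,j}\in\ZZ^n$, roots of unity $\zeta_{i,j}$ and $x\in\Gm^n(\Qb)$. Suppose that $y=(\zeta_{i,j}x^{m_{i,j}})$ is a common zero of the $P_i$, and that $y^u\ne1$ for all nonzero $u\in\ZZ^r$ with entries in $[-B',B']$. Then $\MV(\Delta_1,\dots,\Delta_n)>0$, and
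\[
\big|\MV(\Delta_1,\dots,\Delta_n)\,\h_{\ol D_0}(x)-I(\ol D_0)\big|\le\eps\,\big(I(\ol D_0)+I(\ol D_0^{\mathrm{can}})\big)
\]
for every nef toric metrized divisor $\ol D_0$ over $K$.
\end{corollary}

\begin{proof}
The variety $Y=\prod_i\{P_i=0\}$ is transverse of dimension $r-n$, because no $P_i$ is a binomial. The point $y$ lies in an algebraic subgroup whose identity component is defined by $\ker A$, and $\rk\ker A\ge r-n$. For large $B'$, Theorem \ref{thm:2} applies, and it shows in particular that $A$ has rank $n$. Replacing $\ZZ^n$ by the image of $A$ divides mixed volumes and mixed integrals by the same index, and a multiple of $\ol D_0$ descends to the new torus. So we may assume that $A$ is surjective, and we conclude by Proposition \ref{prop:MI}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
It is enough to consider a sequence of exponents that are $l$-general. Let $Y$ be as in the previous proof, $k=r-n$ and $\Lambda=\ker A$.

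Let $x$ be a non-torsion zero, $y=(x^{m_{i,j}})$, and $X$ the locus of $y$ over $\Qb$. Let $M'\subset\ZZ^r$ be the lattice of characters whose restriction to $X$ is a root of unity. If $\rk M'\ge n$, then $A(M')$ has finite index in $\ZZ^n$ and $x$ is torsion. Hence $\rk M'<n$, and so $\Lambda\cap M'=0$ by the generality of the exponents. The image of $\Lambda$ in $\ZZ^r/M'$ thus has rank $k$. Apply Corollary \ref{cor:ZP} to a torsion translate of $X$ inside the subtorus defined by $M'$. We get $\dim X\ge k$, so that $X=Y$ and $M'=0$. Corollary \ref{cor:strict} now gives \eqref{eq:each}.

We turn to the zero cycle. The map $A$ is injective on the support of each $P_i$, and so $\Delta_i$ is the Newton polytope of $f_i$. In every nonzero direction, the initial form of some $f_i$ is a monomial. Otherwise there would be nonzero differences $u_i$ of exponents of $P_i$ with all the $Au_i$ in a hyperplane, contrary to the generality of the exponents. By Bern\v{s}tein's criterion \cite{Ber75}, all zeros are isolated and
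\[
\deg Z(f_1,\dots,f_n)=\MV(\Delta_1,\dots,\Delta_n)=:V.
\]
Torsion points have canonical height zero. Hence \eqref{eq:total} follows from \eqref{eq:each} once we show that they contribute $o(V)$ to this degree. The multiplicity of an isolated zero in the torus is bounded in terms of $n$ and of the number of monomials \cite{Gab95}, so it suffices to count these points.

By Laurent's theorem \cite{Lau84}, the torsion points of $\{P_i=0\}$ lie in finitely many torsion cosets contained in this hypersurface. Each has codimension at least two. Fix one such coset for each $i$, with a nonzero character $u_i\in\ZZ^{r_i}$ that is constant on it. For $i=1$, fix a second such character $u_1'$, independent of $u_1$. Set
\[
D=\det(Au_1,Au_2,\dots,Au_n),\qquad D'=\det(Au_1',Au_2,\dots,Au_n).
\]
The number of points $x$ that map to the product of these cosets is at most the index $g$ in $\ZZ^n$ of the lattice generated by $Au_1'$ and the $Au_i$. This index divides the nonzero integers $D$ and $D'$. Both are $O(V)$ by the monotonicity of mixed volumes, since the Newton polytope of each $P_i$ has full dimension. If $g$ were not $o(V)$, then $u=(D'u_1-Du_1')/g$ would be a fixed nonzero vector of $\ZZ^{r_1}$ with $\det(Au,Au_2,\dots,Au_n)=0$. This is impossible, and so $g=o(V)$.
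\end{proof}

\section{Comparisons and examples}\label{sec:examples}

In this section we compare our results with earlier ones, compute the limits in Example \ref{exm:1}, and state what remains open.

The upper bound of \cite[Theorem 1.1]{MS19} holds for all systems. By the triangle inequality, its Archimedean roof functions are at least as large as ours, and Theorem \ref{thm:1} shows that ours give the true size of the height for generic exponents. Some condition on the exponents is necessary, as the polynomial $1+x+x^2$ shows.

In \cite{DHS24} the system is fixed first, and the torsion twists must then be generic with respect to it. Corollary \ref{cor:strict} makes the zero-dimensional case of that theorem uniform in the exponents and in the height function, and Theorem \ref{thm:1} needs no twist at all.

Amoroso, Masser and Zannier \cite{AMZ17} bounded the height of the isolated points of $C\cap[N]^{-1}V$, for a curve $C$ and a subvariety $V$ of a torus. They pointed out that $C\times V$ escapes Habegger's theorem. Theorem \ref{thm:2} applies to $X\times V$ for transverse varieties $X$ and $V$ of any complementary dimensions. Outside $\Sigma$, it gives the asymptotic value of the height.

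\begin{example}\label{exm:2}
Let $P_i=1+y_{i,1}+\dots+y_{i,n}$, with exponents as in Example \ref{exm:1}. Let $\vartheta\ge0$ be the dual of the Archimedean Ronkin function of $1+y_1+\dots+y_n$, defined on the standard simplex. The non-Archimedean roof functions vanish. The mixed integral of nonnegative functions is the mixed volume of the regions under their graphs. By the multilinearity and the continuity of mixed volumes, Theorem \ref{thm:1} gives
\[
\lim N_1\h(x)=\MI(0,\vartheta,c_2\vartheta,\dots,c_n\vartheta),\qquad\text{where }c_i=\lim N_1/N_i.
\]
For $n=2$ and $c_2=1$, this mixed integral equals $2\zeta(3)/(3\zeta(2))$ by \cite{GS23}. When all the $c_i$ vanish, it is the canonical height of the hyperplane, that is, the logarithmic Mahler measure of $1+y_1+\dots+y_n$ \cite{Gua18}. For $n=3$ this is $7\zeta(3)/(2\pi^2)$ \cite{Smy81}. In these two cases, the bound in terms of lengths from \cite{MS19} shows that the average of $N_1\h(x)$ over the zeros is asymptotically at most $2\log3$ and $\log4$, respectively.
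\end{example}

Our proofs give no explicit value for $B$ or $\Sigma$. They do not cover systems containing binomial equations, because $Y$ is then not transverse. Finally, for $n=1$ the exponents are $B$-general exactly when they satisfy no short linear relation, whereas for $n\ge2$ our condition is stronger. This suggests the following question.

\begin{question}
Does \eqref{eq:total} hold whenever $\MV(\Delta_1,\dots,\Delta_n)>0$ and $\ker A$ contains no nonzero vector with entries in $[-B,B]$, for a suitable $B$?
\end{question}

\end{document}
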